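\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem*{thmstar}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\Berg}{\mathrm{Berg}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\wV}{\widetilde V}

\title{A sharp Arakelov inequality for subvarieties\\ of quotients of bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an arithmetic quotient of a bounded symmetric domain, with holomorphic sectional curvature at most $-\gamma$. Cadorel's criterion for the $p$-dimensional subvarieties of $X$ to be of general type is governed by a curvature constant $C_p$. We show that, for subvarieties without factors of small dimension, $C_p$ can be replaced in every domain by $\frac{p+1}{2}\gamma$, which is its value for the ball. The criterion comes from an Arakelov inequality whose constant is optimal. This inequality holds above a dimension which is linear in the rank, and we show that a linear threshold is necessary.

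As an application, in any neat Shimura variety of abelian type and rank $r$, every subvariety with simple monodromy and dimension at least $18r$ is of general type.
\end{abstract}

\section{Introduction}

A complex projective variety is of \emph{general type} when its smooth models have a big canonical bundle. Lang \cite{lang} conjectured that the subvarieties of such a variety are again of general type, except for those lying in a fixed proper algebraic subset. Compactified quotients of bounded symmetric domains are a classical testing ground for this conjecture. After a finite cover, they become of general type \cite{AMRT, mum77} and hyperbolic modulo their boundary \cite{nad89, rou}, and all their subvarieties outside the boundary become of general type \cite{bru}. Cadorel \cite{cad} derived these hyperbolicity results from a single criterion, which takes the dimension of the subvariety into account.
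\medskip

Let $\Omega$ be a bounded symmetric domain, let $\Gamma$ be a torsion free arithmetic lattice, and let $X=\Gamma\backslash\Omega$. Let $\overline X=X\sqcup D$ be a desingularization of the Baily--Borel compactification, with $D$ a simple normal crossing divisor. We write $L_0$ for the pull-back of the ample canonical bundle of the Baily--Borel compactification, $L_\alpha=L_0-\alpha D$, and $\mathbb B(L_\alpha)$ for the stable base locus. The Bergman metric is normalized by $\mathrm{Ric}=-\omega_\Berg$, and $-\gamma$ is the maximum of its holomorphic sectional curvature. Let $C_p$ be the largest constant such that $\mathrm{Ric}\le -C_p\,\omega_\Berg$ on all germs of $p$-dimensional submanifolds of $\Omega$.

\begin{thmstar}[{Cadorel \cite[Theorem 1]{cad}}]
If $L_\alpha$ is effective for some rational $\alpha>1/C_p$, then every subvariety $V\not\subset\mathbb B(L_\alpha)\cup D$ of dimension at least $p$ is of general type. Moreover, $\overline X$ is infinitesimally $p$-measure hyperbolic modulo $\mathbb B(L_\alpha)\cup D$.
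\end{thmstar}

The method was carried over to singular quotients of bounded domains in \cite{CDG}. Ma \cite{ma} studied the same question on orthogonal modular varieties, using holomorphic tensors as Weissauer \cite{wei} did on Siegel varieties. Recently, Rapion \cite{rap} determined the degrees $p$ for which $\Omega^p_{\overline X}(\log D)$ is big in the sense of Viehweg.

For the ball, $C_p=\frac{p+1}{2}\gamma$. In higher rank, $C_p$ may grow very slowly. For the Siegel space $\mathbb H_g$, we have $\gamma=\frac{2}{g(g+1)}$, and by \cite{cad},
\[
C_p=\frac{g}{g-k}\,\gamma\qquad\text{for } p=\frac{k(k+1)}2+1,\quad 0\le k<g .
\]
Thus $C_p\le 2\gamma$ up to $p=g^2/8$. These values are attained on actual subvarieties, namely on the quotients of $\mathbb H_1\times\mathbb H_k$, with $\mathbb H_1$ embedded diagonally in $\mathbb H_{g-k}$. Such a subvariety has a one-dimensional factor, so its total dimension is of no help. Our goal is to show that the constant of the ball is valid in every domain, provided that dimensions are counted factor by factor.
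\medskip

Let $V\not\subset D$ be an irreducible subvariety of positive dimension. Let $j:\wV\to\overline X$ be a resolution of $V$ such that the reduced divisor $F=j^{-1}(D)$ has simple normal crossings. Let $M$ be the identity component of the $\Q$-Zariski closure of the image of $\pi_1(\wV\setminus F)$ in $\Gamma$. By the theorem of Deligne and Andr\'e (see \cite{andre, moonen}), $M$ is semisimple, and a lift of $V$ lies in a single orbit $\Omega_V$ of $M(\mathbb R)^+$. This orbit is a totally geodesic symmetric subdomain of $\Omega$. The $\Q$-simple factors $M_1,\dots,M_s$ of $M$ give a product decomposition of $\Omega_V$. Hence a finite \'etale cover of $\wV\setminus F$ maps, generically finitely, to a product $X_1\times\dots\times X_s$ of arithmetic quotients.

\begin{defi}
The \emph{factors} of $V$ are the closures $V_i$ of the images of this cover in the $X_i$. We let $\delta(V)=\min_i\dim V_i$. We say that $V$ is \emph{simple} if $s=1$, in which case $\delta(V)=\dim V$.
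\end{defi}

If $\Gamma$ is irreducible and $V$ lies in no proper totally geodesic subvariety, then $\Omega_V=\Omega$ and $V$ is simple. This applies to every subvariety through a very general point of $X$.

Figure \ref{table} lists the irreducible domains, with their dimension $n$, rank $r$ and genus $h$, and defines a threshold $\nu$. We let $\nu(V)$ be the largest value of $\nu$ among the irreducible factors of $\Omega_V$. If $r_\Omega$ denotes the largest rank of an irreducible factor of $\Omega$, we always have $\nu(V)<6\,r_\Omega$.

\begin{figure}[!h]
\centering
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
 & $\mathrm I_{a,b}$, $a\le b$ & $\mathrm{II}_a$, $a\ge5$ & $\mathrm{III}_a$, $a\ge 2$ & $\mathrm{IV}_n$, $n\ge5$ & V & VI\\
\hline
$n$ & $ab$ & $a(a-1)/2$ & $a(a+1)/2$ & $n$ & 16 & 27\\
$r$ & $a$ & $\lfloor a/2\rfloor$ & $a$ & 2 & 2 & 3\\
$h$ & $a+b$ & $2a-2$ & $a+1$ & $n$ & 12 & 18\\
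\hline
$\nu$ & $a-1$ & $2a-2$ & $a-1$ & 3 & 11 & 16\\
\hline
\end{tabular}
\caption{The irreducible bounded symmetric domains}\label{table}
\end{figure}

Our main result is the following criterion.

\begin{thm}\label{thmcrit}
Let $p\ge1$. Suppose that $L_\alpha$ is effective for some rational number
\[
\alpha>\frac{2}{(p+1)\,\gamma}.
\]
Then every subvariety $V\not\subset\mathbb B(L_\alpha)\cup D$ with $\delta(V)\ge\max(p,\nu(V))$ is of general type.
\end{thm}

For these subvarieties, $C_p$ is thus replaced by $\max(C_p,\frac{p+1}2\gamma)$. For $\mathbb H_g$ and $p$ close to $g^2/8$, the gain is a factor of about $g^2/32$. In small codimension, no condition on the factors is needed. Indeed, for $g\ge3$ a proper totally geodesic subdomain of $\mathbb H_g$ has codimension at least $g-1$ \cite[Theorem 5.2]{BOR}. So for \emph{all} subvarieties of codimension $g-2$, the constant $\frac3{g+1}$ of \cite{cad} can be replaced by $\frac{g-1}{2(g+1)}$.

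Theorem \ref{thmcrit} follows from an Arakelov inequality, which also sharpens the volume estimate of \cite[Theorem 2]{cad}.

\begin{thm}\label{thmpsef}
Let $V\not\subset D$ be a subvariety with $\delta(V)\ge\nu(V)$, and let $c=\frac{\delta(V)+1}{2}\gamma$. Then
\[
K_{\wV}+F-c\,j^*L_0\quad\text{is pseudo-effective.}
\]
If moreover $V\not\subset\mathbb B(L_\alpha)$ and $0\le t<c\alpha$, then
\[
\mathrm{vol}\big(K_{\wV}+(1-t)F\big)\ \ge\ \Big(c-\frac t\alpha\Big)^{\dim V}\,\big(L_0^{\dim V}\cdot V\big).
\]
\end{thm}

Pointwise curvature bounds cannot distinguish a simple subvariety from a product. We work instead with Harder--Narasimhan filtrations relative to movable curves. The Ax--Schanuel theorem for principal bundles \cite{BCFN, BT} puts the tangent space of $V$ in general position with respect to these filtrations, and this gives lower bounds on the individual slopes of $\Omega^1_{\wV}(\log F)$.

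The idea of deducing generic transversality from an Ax--Schanuel theorem appears in \cite{gao, KU, GMST}. The factor $\frac{p+1}2$ is familiar from Royden's lemma \cite{roy}. It also appears in the Arakelov inequalities of Viehweg and Zuo \cite{VZ}, where degrees are measured against the log-canonical polarization. See \cite{CGT} for recent work on these inequalities.

\subsection{Sharpness}

One would like to drop the hypothesis $\delta(V)\ge\nu(V)$ in Theorem \ref{thmpsef}. This is impossible: in type I, the threshold $r-1$ cannot even be lowered to $r/8$.

\begin{thm}\label{thmsharp}
\begin{enumerate}
\item For all $r,p\ge1$, some quotient of $\mathrm I_{r,rp}$ contains a simple subvariety $V$ of dimension $p$ with $\nu(V)=0$ and $K_{\wV}+F\equiv\frac{p+1}2\gamma\, j^*L_0$. Hence the constant in Theorem \ref{thmpsef} is optimal, for every rank and every dimension.
\item For every large multiple $m$ of $4$, some quotient of $\mathrm I_{8m-1,\,20m-1}$ contains a simple subvariety $V$ of dimension $p=m+1$ for which $K_{\wV}+F-\frac{p+1}2\gamma\, j^*L_0$ is not pseudo-effective.
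\end{enumerate}
\end{thm}

We do not know whether a smaller constant, still linear in $p$, is valid below the threshold. Our results concern only the algebraic half of Cadorel's theorem, and we do not improve his statement on $p$-measure hyperbolicity.

\subsection{Application to Shimura varieties of abelian type}

Using \cite{BT18}, Cadorel showed that in a ball quotient with unipotent cusps, all subvarieties of dimension at least $6$ are of general type. Theorem \ref{thmpsef} gives an analogue in arbitrary rank, with no hypothesis on $L_\alpha$.

Let $G$ be the adjoint $\Q$-group defining $\Gamma$. We say that $X$ is of \emph{abelian type} if the simply connected cover of $G$ has a $\Q$-homomorphism to some $\mathrm{Sp}_{2g}$ which induces an equivariant holomorphic embedding $\Omega\to\mathbb H_g$. Siegel, Hilbert, unitary and orthogonal modular varieties are all of this type.

\begin{thm}\label{thmab}
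Assume that $X$ is of abelian type and that $\Gamma\subset G(\Q)$ is neat. Then every subvariety $V\not\subset D$ with $\delta(V)+1>2\pi e\,r_\Omega$ is of general type. In particular, this holds for every simple subvariety of dimension at least $18\,r_\Omega$.
\end{thm}

The bound does not depend on the lattice, on $\dim\Omega$, or on the number of irreducible factors of $\Omega$.

\subsection{Organization of the paper}

In Section \ref{secslopes}, we prove two inequalities on the slopes of the logarithmic cotangent bundle. In Section \ref{secproof}, we combine them to prove Theorems \ref{thmcrit} and \ref{thmpsef}. Section \ref{secsharp} contains the examples of Theorem \ref{thmsharp}, and Section \ref{secab} the proof of Theorem \ref{thmab}.

\section{Slopes of the logarithmic cotangent bundle}\label{secslopes}

Until Section \ref{secend}, we work in the following setting. The group $M$ is simply connected and $\Q$-simple, its symmetric space is a product $\Omega=\Omega_1\times\dots\times\Omega_d$ of irreducible domains, and $\Gamma\subset M(\Q)$ is a neat arithmetic group. We consider a projective manifold $Y$ of dimension $p\ge1$, a simple normal crossing divisor $F\subset Y$, and a generically finite morphism $Y\setminus F\to\Gamma\backslash\Omega$ whose monodromy is Zariski dense in $M$. By Borel's extension theorem, $Y$ maps to the Baily--Borel compactification. We still write $L_0$ for the pull-back of its canonical bundle.

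The $\Omega_j$ all have the same Dynkin type, hence the same genus $h$. We denote their dimensions by $n_j$ and their ranks by $r_j$. On $\Omega_j$, the holomorphic sectional curvature of $\omega_\Berg/h$ has range $[-2,-2/r_j]$ (see \cite{mok}). The number $1/\gamma$ is additive under products, so
\begin{equation}\label{eqgamma}
\frac1\gamma=\frac h2\sum_j r_j .
\end{equation}

\subsection{Hodge bundles}

Representations of $M_\C$ define polarized complex variations of Hodge structure on $Y\setminus F$, with unipotent local monodromies. Their Hodge bundles have canonical extensions to $Y$, whose first Chern classes are represented by the curvature forms \cite{schmid, mum77}. Let $\cP_j$ be the canonical extension of the pull-back of the cotangent bundle of $\Omega_j$, and let $\cP=\bigoplus_j\cP_j$. Then $\det\cP\equiv L_0$, and the codifferential is a generically surjective morphism
\[
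\theta:\cP\longrightarrow\cA:=\Omega^1_Y(\log F).
\]

If $\Omega_j$ is of type I, II or III, the standard representation gives a flat bundle $H$ with a single nontrivial Hodge subbundle $E$, of rank $a$. Let $E^\dagger=(H/E)^*$. In type I it has rank $b$. In types II and III we have $E^\dagger=E$, and we put $b=a$. The bundle $\cP_j$ is $E\otimes E^\dagger$, $\bigwedge^2E$ or $\mathrm{Sym}^2E$ respectively. In all three cases we denote the product $E\otimes E^\dagger\to\cP_j$ by a dot.
\medskip

Fix a movable curve class $\xi$ on $Y$. All degrees and slopes are taken with respect to $\xi$. Harder--Narasimhan filtrations exist in this generality, and they are compatible with tensor products \cite{GKP}. For a bundle $\mathcal B$, we write $\mathcal B^{\ge t}$ for the step of the filtration made of the slopes at least $t$. Slopes are listed with multiplicity. We use two standard consequences of the Chern--Weil formula on the general curve of a covering family (see \cite{simpson}).
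\begin{enumerate}
\item[(P1)] A Griffiths semipositive Hodge bundle has non-negative slopes. This applies to $E$, $E^\dagger$ and $\cP$. Since $\theta$ is generically surjective, the slopes of $\cA$ are non-negative too.
\item[(P2)] A subsheaf of $E\oplus H/E$ which is stable under the Higgs field has non-positive degree.
\end{enumerate}
We set
\[
N(t)=\rk\cA^{\ge t},\qquad Q=(K_Y+F)\cdot\xi=\int_0^\infty N(t)\,dt,\qquad \tau_j=\frac{\deg\cP_j}{h\,r_j}\ge0 .
\]

Our first inequality is a form of the usual proof of Arakelov inequalities \cite{VZ}.

\begin{lem}\label{lemhiggs}
Let $\Omega_j$ be of type I, II or III, and let $x_1$ be the largest slope of $E$. Then $\int_{x_1}^\infty N(t)\,dt\ge x_1$.
\end{lem}

\begin{proof}
Let $m$ be the rank of $E^{\ge x_1}$, and let $\mu_1,\dots,\mu_p$ be the slopes of $\cA$. The slopes of $E^{\ge x_1}\otimes\cA^*$ are the $x_1-\mu_l$, each repeated $m$ times. Let $\mathcal I\subset H/E$ be the image of this sheaf under the Higgs field. The degree of a quotient is at least the sum of the negative slopes, so
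\[
\deg\mathcal I\ge-m\sum_l(\mu_l-x_1)_+=-m\int_{x_1}^\infty N(t)\,dt .
\]
On the other hand, (P2) gives $mx_1+\deg\mathcal I\le0$.
\end{proof}

For the other types, a curvature estimate will be enough. We put $n^0=1$, $5$, $10$ in types IV, V, VI respectively.

\begin{lem}\label{lemcurv}
If $\Omega_j$ is of type IV, V or VI, the sum of the $q$ smallest slopes of $\cP_j$ is at least $(q-n^0)\,r_j\tau_j$.
\end{lem}

\begin{proof}
Every tangent vector $v$ is tangent to a maximal polydisk \cite{mok}. Let $v_k$ be its coordinates there. Up to a fixed positive factor, the curvature of $\cP_j$ in the direction $v$ is $\sum_k|v_k|^2D_k$, where $D_k$ is the action of the coroot of a long non-compact root. The eigenvalues of $D_k$ are $2$, $1$ and $0$, with multiplicities $1$, $h-2$ and $n^0$. Its trace is $h$, and any $q$ of its eigenvalues have sum at least $q-n^0$. Hence $\bigwedge^q\cP_j\otimes(\det\cP_j)^{-(q-n^0)/h}$ is Griffiths semipositive, and (P1) applies.
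\end{proof}

\subsection{Transversality}

We need the following form of the Ax--Schanuel theorem.

\begin{thmstar}[{\cite[Theorem A]{BCFN}, \cite{BT}}]
Consider a polarized integral variation of Hodge structure on a smooth variety, whose monodromy has connected Zariski closure $\mathbf G$. Let $P$ be the associated algebraic flat principal $\mathbf G_\C$-bundle. Let $W\subset P$ be an algebraic subvariety, and let $\Lambda$ be a component of the intersection of $W$ with a horizontal leaf. If $\dim W-\dim\Lambda<\dim\mathbf G$, then the Zariski closure of the projection of $\Lambda$ has algebraic monodromy group strictly smaller than $\mathbf G$.
\end{thmstar}

We apply it to the adjoint variation, for which $\mathbf G=M^{\mathrm{ad}}$. Let $Z$ be a flag variety of $M_\C$, and let $\mathcal Z$ be the associated flat bundle over a Zariski open subset of $Y\setminus F$. Let $\cS\subset\mathcal Z$ be an irreducible algebraic subvariety of codimension $c$, smooth over this open subset. For $s\in\cS$ lying over $y$, the horizontal lift gives a linear map $\kappa_s$ from $T_yY$ to the normal space of $\cS$ at $s$.

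\begin{prop}\label{proptrans}
For general $s\in\cS$, the map $\kappa_s$ has rank $\min(p,c)$.
\end{prop}

\begin{proof}
Suppose that the generic dimension $k$ of $\ker\kappa_s$ is larger than $\max(0,p-c)$. Choose $s$ where this dimension is $k$, lying over a Hodge generic point $y$ at which $Y\setminus F\to\Gamma\backslash\Omega$ is immersive. A flat trivialization near $y$ gives a local projection $\cS\to Z$, and the kernel of its differential is the horizontal lift of $\ker\kappa$. Let $z$ be the image of $s$. By the constant rank theorem, the fiber over $z$ projects onto a $k$-dimensional germ at $y$.

The algebraic set $W=\{g\in P\;;\;g\cdot z\in\cS\}$ has pure codimension $c$ in $P$, and it contains a horizontal lift of this germ. Since
\[
\dim W-k=\dim M+p-c-k<\dim M,
\]
the germ lies in an irreducible subvariety $Y'$ whose algebraic monodromy group is smaller than $M^{\mathrm{ad}}$. As $y\in Y'$, the generic Mumford--Tate group on $Y'$ is still $M^{\mathrm{ad}}$. By \cite{andre}, the algebraic monodromy group of $Y'$ is a normal $\Q$-subgroup of $M^{\mathrm{ad}}$, so it is trivial. A finite cover of $Y'_{\mathrm{reg}}$ then maps to the bounded domain $\Omega$, and such a map is constant. This contradicts the immersivity at $y$, since $k>0$.
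\end{proof}

For each factor of type I, II or III, let $x_1\ge\dots\ge x_a\ge0$ be the slopes of $E$. Over a Zariski open subset, we choose a complete flag of algebraic subbundles $E_1\subset\dots\subset E_a=E$ refining the Harder--Narasimhan filtration. Then, for $t\ge0$,
\begin{equation}\label{eqprod}
E_i\cdot(E^\dagger)^{\ge t}\subset\cP_j^{\ge x_i+t},\qquad\text{and in particular}\qquad E_i\cdot E^\dagger\subset\cP_j^{\ge x_i}.
\end{equation}
If $U$ is a $u$-dimensional subspace of a fiber of $E$, we let $d_u=\dim U\cdot E^\dagger$. In types I, II and III respectively,
\[
d_u=ub,\qquad d_u=ua-\tfrac{u(u+1)}2,\qquad d_u=ua-\tfrac{u(u-1)}2 .
\]

\begin{defi}\label{defitest}
A \emph{test space} in a fiber of $\cP_j$ is one of the following subspaces $S_j$. Each comes with a \emph{cost} $c_j$.
\begin{enumerate}
\item[(a)] The zero space, with cost $0$, or the whole fiber, with cost $n_j$.
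\item[(b)] In types I, II and III, the space $U\cdot E^\dagger$, where $U\subset E_i$ has dimension $u$ (with $u<a$ in type II). Its cost is $d_u+u(a-i)$.
\item[(c)] In type I, the space $E\otimes U$, where $U\subset E^\dagger$ has dimension $u$. Its cost is $ua$.
\end{enumerate}
\end{defi}

Here is our second inequality.

\begin{prop}\label{proptest}
For each $j$, fix a kind of test space, together with the integers $i$ and $u$. If the point $y$ and the subspaces $U$ are general, then for all $t$,
\begin{equation}\label{eqtest}
N(t)\ \ge\ \sum_j\dim\big(S_j\cap\cP_{j,y}^{\ge t}\big)-\Big(\sum_jc_j-p\Big)_+ .
\end{equation}
\end{prop}

\begin{proof}
We attach to each nonzero test space a flag variety $Z_j$ and a subvariety $\cS_j$ of codimension $c_j$ in the corresponding flat bundle.

In case (a), $Z_j$ is the compact dual of $\Omega_j$, and $\cS_j$ is the section given by the period map. In case (b), $Z_j$ is the Grassmannian of $u$-planes in the standard representation, isotropic in types II and III, and $\cS_j=\mathrm{Gr}(u,E_i)$. This has codimension $u(a-i)$ in $\mathrm{Gr}(u,E)$. The normal space of $\mathrm{Gr}(u,E)$ at $U$ is the subspace of $\mathrm{Hom}(U,H/E)$ dual to $U\cdot E^\dagger$. Up to sign, the horizontal lift maps $T_yY$ to it by the Higgs field restricted to $U$. Case (c) is case (b) for the dual variation, with the full Hodge subbundle.

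In each case, $S_j$ is a subspace of the conormal space of $\cS_j$, on which the transpose of $\kappa$ is $\pm\theta$. Apply Proposition \ref{proptrans} to the fiber product of the $\cS_j$. The kernel of the transpose of $\kappa$ has dimension $(\sum c_j-p)_+$, so the kernel of $\theta$ on $\bigoplus S_j$ has at most this dimension. Since $\theta(\cP^{\ge t})\subset\cA^{\ge t}$, the result follows.
\end{proof}

We are free to choose different test spaces for different values of $t$. Those which we do not mention are taken to be zero.

\section{The Arakelov inequality}\label{secproof}

\subsection{Case of one factor}

\begin{prop}\label{propone}
Let $\Omega_j$ be a factor whose threshold satisfies $\nu\le p\le n_j$. Then $Q\ge(p+1)\tau_j$.
\end{prop}

\begin{proof}
Take for $S_j$ the whole fiber. By \eqref{eqtest}, we have $N(t)\ge\rk\cP_j^{\ge t}-(n_j-p)$. So $Q$ is at least the sum of the $p$ smallest slopes of $\cP_j$. If $p=n_j$, this gives $Q\ge hr_j\tau_j$, and we conclude since $hr_j>n_j$. In types IV, V and VI, we conclude by Lemma \ref{lemcurv}, because $r_j(p-n^0)\ge p+1$ when $p\ge\nu$.

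Assume now that $p<n_j$ and that the type is I, II or III. Let $e=\deg E=\deg E^\dagger$. Then $\tau_j=e/a$ in types I and III, while $\tau_j=e/(2r_j)\le e/(a-1)$ in type II. Put $x_{a+1}=0$, $\rho_i=N(x_i)$ and $T=\int_{x_1}^\infty N(t)\,dt$. Since $N$ is non-increasing,
\begin{equation}\label{eqabel}
Q\ge T+\sum_{i=1}^a\rho_i\,(x_i-x_{i+1}),\qquad\text{whereas}\qquad e=\sum_{i=1}^a i\,(x_i-x_{i+1}).
\end{equation}
The test space just used gives $\rho_a=p$. With a line $U\subset E_i$ in (b), we obtain from \eqref{eqprod} and \eqref{eqtest} that
\begin{equation}\label{eqrho}
\rho_i\ge\min(d_1,\,p-a+i).
\end{equation}
If $p\ge d_1+a-i$, the same test space gives $N(x_i+t)\ge\dim U\cdot(E^\dagger)^{\ge t}$ for $t\ge0$. Integrating in $t$, we find
\begin{align}
\int_{x_i}^\infty N(t)\,dt&\ge e &&\text{in types I and III, if } p\ge a+b-i,\label{eqtop}\\
T&\ge e-x_1 &&\text{in type II, where } p\ge 2a-2 .\label{eqtopII}
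\end{align}

\textbf{Case 1: types I and III, with $a-1\le p\le b+1$.} Here $\rho_i\ge p-a+i$ for all $i$. Since $p+1\ge a$, this gives $\rho_i+1\ge(p+1)i/a$. By Lemma \ref{lemhiggs}, $T\ge\sum_i(x_i-x_{i+1})$. So \eqref{eqabel} yields $Q\ge(p+1)e/a$.
\medskip

\textbf{Case 2: types I and III, with $b+2\le p\le a+b-2$.} Let $k=a+b-p$, so that $2\le k\le a-2$, and let $\varepsilon=\tau_j-x_k$. By \eqref{eqrho}, $\rho_i\ge b-k+i$ for $i\le k$. Using \eqref{eqtop} with $i=k$, we get
\[
Q\ge bx_k+e=(a+b)\tau_j-b\varepsilon .
\]
This is enough if $b\varepsilon\le(k-1)\tau_j$.

Suppose that $b\varepsilon>(k-1)\tau_j$, so that $\varepsilon>0$. By Lemma \ref{lemhiggs},
\[
Q\ge x_1+\sum_{i<k}(b-k+i)(x_i-x_{i+1})+bx_k=(b-k+1)x_1+\sum_{i\le k}x_i .
\]
Since $\tau_j$ is the mean of the $x_i$, we have
\[
(k-1)(x_1-\tau_j)\ \ge\ \sum_{i\le k}(x_i-\tau_j)\ =\ \sum_{i>k}(\tau_j-x_i)\ \ge\ (a-k)\varepsilon .
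\]
Therefore
\[
Q-(b+1)\tau_j\ge\Big(\frac{b-k+1}{k-1}+1\Big)(a-k)\varepsilon=(a-k)\frac{b\varepsilon}{k-1}\ge(a-k)\tau_j .
\]
This is the result, because $b+1+a-k=p+1$.
\medskip

\textbf{Case 3: types I and III, with $p\ge a+b-1$.} By \eqref{eqtop}, $T\ge e$. In type I, use (c) with $u=\lfloor p/a\rfloor$. Then $\rho_i\ge ui$, so $Q\ge(u+1)e\ge(p+1)e/a$.

In type III, let $u$ be such that $d_u\le p<d_{u+1}$, and use (b) with a general $U\subset E$. Such a $U$ is spanned by the last $u$ vectors of a basis adapted to the flag. Counting monomials in $U\cdot E\cap E_i\cdot E$, we get
\[
\rho_i\ge\sum_{l=1}^i\min(u,\,a+1-l)\ge\frac ia\,d_u ,
\]
because the summands are non-increasing and their sum up to $l=a$ is $d_u$. Thus $Q\ge(d_u+a)e/a\ge(p+1)e/a$.
\medskip

\textbf{Case 4: type II.} By \eqref{eqabel} and \eqref{eqtopII}, it suffices to check that
\begin{equation}\label{eqII}
\rho_i+i-1\ge\frac{(p+1)\,i}{a-1}\qquad(1\le i\le a).
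\end{equation}
For $i=a$, this reads $p+1\le(a-1)(a-2)$, which holds since $p<a(a-1)/2$ and $a\ge5$.

Let $i\le a-1$, and let $u$ be such that $d_u\le p<d_{u+1}$. Then $p+1\le d_u+a-1-u\le(u+1)(a-1)$. The count of Case 3 now gives
\[
\rho_i\ge\sum_{l=1}^i\min(u,\,a-l)\ge\frac{i}{a-1}\,d_u ,
\]
which proves \eqref{eqII} when $ui\ge a-1$. If $ui\le a-2$, then \eqref{eqrho} gives $\rho_i\ge a-1\ge ui+1$. The left-hand side of \eqref{eqII} is then at least $(u+1)i$, which is enough.
\end{proof}

\subsection{Case of several factors}

\begin{prop}\label{propsimple}
Assume that $p\ge\nu$ for every factor $\Omega_j$. Then $K_Y+F-\frac{p+1}2\gamma L_0$ is pseudo-effective.
\end{prop}

\begin{proof}
Let $\tau=\sum r_j\tau_j/\sum r_j$. By \eqref{eqgamma}, $\frac\gamma2L_0\cdot\xi=\tau$. The pseudo-effective cone is dual to the cone of movable curves \cite{BDPP}, so we have to prove that $Q\ge(p+1)\tau$.

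Number the factors so that $\tau_1\ge\dots\ge\tau_d$. If $p\le n_1$, Proposition \ref{propone} gives the result. Otherwise, write
\[
p=n_1+\dots+n_{k-1}+q,\qquad k\ge2,\quad 1\le q\le n_k .
\]
We will use Chebyshev's sum inequality in the following form:
\begin{equation}\label{eqcheb}
\sum_j w_j\tau_j\ge\Big(\sum_j w_j\Big)\tau\qquad\text{if } w_j/r_j \text{ is non-increasing in } j .
\end{equation}

Let $\sigma=a-1$ if $\Omega_k$ is of type I, II or III, and $\sigma=n^0$ otherwise. We claim that
\begin{equation}\label{eqgreedy}
Q\ge\sum_{j<k}hr_j\tau_j+(q-\sigma)_+\,\tau_k .
\end{equation}
Take for $S_j$ the whole fiber when $j<k$. After integration of \eqref{eqtest}, these spaces contribute the first sum. We choose $S_k$ as follows.
\begin{itemize}
\item In types IV, V and VI, take for each $t$ the better of the two spaces in (a). The contribution is the sum of the $q$ smallest slopes of $\cP_k$, and Lemma \ref{lemcurv} applies.
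\item In type I, use (c) with $u=\lfloor q/a\rfloor$. The contribution is at least $u\deg E=ua\tau_k$.
\item In types II and III, use (b) with $i=a$, and with $u=\lfloor q/(a-1)\rfloor$ and $u=\lfloor q/a\rfloor$ respectively. The cost is at most $q$. In a basis of $E$ adapted to the flag and to $U$, each basis vector occurs at least $u$ times among the monomials spanning $U\cdot E$. So the contribution is at least $u\deg E$. This is at least $u(a-1)\tau_k$ in type II, and equals $ua\tau_k$ in type III.
\end{itemize}
This proves \eqref{eqgreedy}. Since $q<hr_k$, we deduce from \eqref{eqcheb} that
\[
Q\ge\Big(p-\sigma+\sum_{j<k}(hr_j-n_j)\Big)\tau .
\]
The number $hr-n$ is equal to $a^2$, $a(a+1)/2$, $n$, $8$, $27$ in types I, III, IV, V, VI. It is at least $(a-1)(a-2)/2$ in type II. Two factors are isomorphic, unless they are both of type I, or form a pair $\mathrm{II}_a$, $\mathrm{IV}_{2a-2}$. Hence $hr_{k-1}-n_{k-1}\ge\sigma+1$, and the proof is complete, except when
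\[
\Omega_{k-1}=\mathrm I_{a,b},\qquad\Omega_k=\mathrm I_{a',b'},\qquad a+b=a'+b'=h,\qquad a'>a^2 .
\]

In this last case, let $E$ and $E'$ be the Hodge subbundles of these two factors. Put $u=\lceil q/a'\rceil\le b'$ and $m=ab+q-ua'$, so that $ab-a'+1\le m\le ab$. Since $(a-1)(a'-a-1)\ge0$, we have $b-b'=a'-a\ge(a'-1)/a$. Therefore
\[
h\ge\frac ma\ge b'\ge\max(u,a).
\]
Given $t>0$, let $i=\rk E^{\ge t}$. Take the whole fiber for $j\le k-2$, take $S_{k-1}=E_i\otimes E^\dagger$ (zero if $i=0$), and take $S_k=E'\otimes U$ with $\dim U=u$. The total cost is $p+ib+i(a-i)-m$. After subtraction of the excess cost in \eqref{eqtest}, the space $S_{k-1}$ contributes
\[
\min\big(ib,\ m-i(a-i)\big)\ge\frac{mi}a ,
\]
where we used $a^2\le m\le ab$. Thus
\begin{equation}\label{eqmixed}
N(t)\ge\sum_{j\le k-2}\rk\cP_j^{\ge t}+\frac ma\rk E^{\ge t}+u\rk(E')^{\ge t}.
\end{equation}
The integral of the right-hand side is $\sum_{j\le k-2}hr_j\tau_j+m\tau_{k-1}+ua'\tau_k$. By \eqref{eqcheb}, it is at least $\big(p+\sum_{j\le k-2}r_j^2\big)\tau$. This is enough if $k\ge3$.

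If $k=2$, let $t^*\ge\tau_1\ge\tau$ be the largest slope of $E\oplus E'$. The right-hand side of \eqref{eqmixed} vanishes for $t>t^*$. So Lemma \ref{lemhiggs} gives $Q\ge p\tau+t^*\ge(p+1)\tau$.
\end{proof}

\subsection{Proof of Theorems \ref{thmcrit} and \ref{thmpsef}}\label{secend}

We return to the notation of the introduction.

\begin{lem}\label{lemkilling}
Let $\Omega'\to\Omega$ be a totally geodesic holomorphic embedding, induced by a $\Q$-homomorphism from a $\Q$-simple group. Then $\omega_\Berg$ restricts to a constant multiple of the Bergman form of $\Omega'$.
\end{lem}

\begin{proof}
Up to a universal factor, both metrics are given by the Killing forms. On each simple factor of the complex Lie algebra of the source, the pulled back Killing form is a rational multiple of the Killing form. The Galois group permutes these factors transitively, so the multiples agree.
\end{proof}

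\begin{proof}[Proof of Theorem \ref{thmpsef}]
Take the $X_i$ to be quotients by neat subgroups of the simply connected covers of the $M_i$. Let $\gamma_i$ and $L_0^{(i)}$ be their curvature constants and Baily--Borel bundles. Let $Y_i$ be a smooth projective model of $V_i$ on which the boundary of $X_i$ has simple normal crossing preimage $F_i$.

Choose a smooth projective model $\pi:Y\to\wV$ of the finite cover, with morphisms $\pi_i:Y\to Y_i$, such that $F_Y=\pi^{-1}(F)$ has simple normal crossings. The cokernel of the injection $\pi_i^*\Omega^1_{Y_i}(\log F_i)\to\Omega^1_Y(\log F_Y)$ has non-negative degree on movable classes. This follows from (P1), which does not require simple monodromy. Hence $K_Y+F_Y-\pi_i^*(K_{Y_i}+F_i)$ is pseudo-effective. By Proposition \ref{propsimple}, so is
\begin{equation}\label{eqfactor}
K_Y+F_Y-\frac{\delta(V)+1}2\,\gamma_i\,\pi_i^*L_0^{(i)} .
\end{equation}

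By Lemma \ref{lemkilling}, the restriction of $\omega_\Berg$ to $\Omega_V$ is a combination of the Bergman forms of the factors, with coefficients $m_i>0$. Thus $\pi^*j^*L_0\equiv\sum_i m_i\pi_i^*L_0^{(i)}$. Since $\Omega_V$ is totally geodesic, we also have $\sum_im_i/\gamma_i\le1/\gamma$. Multiply \eqref{eqfactor} by $\gamma m_i/\gamma_i$ and sum over $i$. As $K_Y+F_Y$ is pseudo-effective, we find that $K_Y+F_Y-c\,\pi^*j^*L_0$ is pseudo-effective. The map $\pi$ is logarithmically \'etale over the generic point of every divisor of $\wV$, so $\pi_*(K_Y+F_Y)=(\deg\pi)(K_{\wV}+F)$. Pushing forward gives the first claim.

If $V\not\subset\mathbb B(L_\alpha)$, then $j^*L_0-\alpha F$ is effective. Hence
\[
K_{\wV}+(1-t)F-\Big(c-\frac t\alpha\Big)j^*L_0=\big(K_{\wV}+F-c\,j^*L_0\big)+\frac t\alpha\big(j^*L_0-\alpha F\big)
\]
is pseudo-effective. Since $j^*L_0$ is nef and big, the volume bound follows.
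\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcrit}]
We have $c\alpha>1$, so we can take $t=1$ in Theorem \ref{thmpsef}.
\end{proof}

\section{Sharpness. Proof of Theorem \ref{thmsharp}}\label{secsharp}

\subsection{Diagonal balls}

Take a hermitian form of signature $(1,p)$ over $\Q(i)$, and the orthogonal sum of $r$ copies of it. This gives a diagonal embedding of the ball $\mathbb B^p$ in $\mathrm I_{r,rp}$. Let $V$ be the image of the ball in a quotient by a neat arithmetic subgroup of the special unitary group. We can take for $\wV$ a smooth toroidal compactification of a ball quotient, after choosing $\overline X$ toroidal.

Let $\ell$ be the Hodge line bundle of the ball. Then $K_{\wV}+F\equiv(p+1)\ell$ by \cite{mum77}. We also have $E=\ell^{\oplus r}$ and $h=r(p+1)$. So $j^*L_0\equiv r^2(p+1)\ell$ and $\gamma=\frac2{r^2(p+1)}$, which gives the stated equality. Since $j^*L_0$ is big, no larger constant is possible. This proves the first point.

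\subsection{A family of cyclic covers}

Let $m$ be a multiple of $4$, and put
\[
R(x)=\prod_{l=1}^{26}(x^m-l),\qquad S(x)=\prod_{i=1}^m(x-s_i).
\]
We consider the curves
\[
y^4=(x^m-t^m)^3\,S(x)^3\,R(x),
\]
which depend on the $p=m+1$ parameters $(t,s_1,\dots,s_m)$. In the language of \cite{DM}, there are $2m$ branch points of weight $3/4$ and $26m$ of weight $1/4$, and there is no branching at infinity.

Let $H$ be the eigenspace of $H^1$ containing $dx/y$. It has rank $28m-2$. Its holomorphic part $E$ consists of the forms $P(x)\,dx/y$ with $\deg P\le8m-2$. The monodromy preserves a $\Z[i]$-lattice and a hermitian form of signature $(a,b)=(8m-1,\,20m-1)$. Hence a finite \'etale cover of the parameter space maps to a neat arithmetic quotient $X$ of $\mathrm I_{a,b}$. Let $V$ be the closure of the image.

\begin{lem}
The subvariety $V$ is simple, of dimension $m+1$.
\end{lem}

\begin{proof}
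On the moduli space $M_{0,28m}$ of all branch configurations, the codifferential of the period map is the multiplication $\C[x]_{\le a-1}\otimes\C[x]_{\le b-1}\to\C[x]_{\le a+b-2}$. It is surjective. Since the roots of $R$ are fixed, our parameter space immerses in $M_{0,28m}$. Thus $\dim V=m+1$.

Letting $s_1$ alone vary gives a Jordan--Pochhammer local system. It is irreducible, because no weight is an integer (see \cite{katz}), and it is generated by pseudo-reflections. A loop of $s_1$ around a root of $R$ acts by a transvection, because the two weights have sum $1$ \cite{DM}.

The connected monodromy group $M_\C$ is semisimple and contains this transvection. The $M_\C$-isotypic component on which the transvection acts nontrivially is therefore irreducible, of dimension at least $2$. Each pseudo-reflection permutes the isotypic components and fixes a nonzero vector of this one, so it preserves it. Hence $H$ is irreducible under $M_\C$. Finally, a semisimple Lie algebra acting on a nontrivial external tensor product contains no nilpotent of rank one. So $M_\C$ is almost simple.
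\end{proof}

Let $Y$ be a smooth projective model of the cover, mapping to $\wV$ and to the space $(\mathbb P^1)^m$ of the $s_i$. We may assume that the reduced preimage $F_Y$ of $D$ has simple normal crossings. The difference between $K_Y+F_Y$ and the pull-back of $K_{\wV}+F$ is effective. So it suffices to show that $K_Y+F_Y-\frac{p+1}2\gamma L_0$ is negative on a connected component $C$ of a general fiber of $Y\to(\mathbb P^1)^m$. Let $k$ be the degree of $t:C\to\mathbb P^1$.

The degenerate values of $t$ are $0$, $\infty$, the $26m$ roots of $R$, and the $m^2$ solutions of $t^m=s_i^m$. At each of the last ones, two points of weight $3/4$ collide transversally. The local monodromy is then a reflection with eigenvalue $e^{2\pi i\cdot 3/2}=-1$ \cite{DM}. Above these values, $C$ has ramification index at most $2$ and does not meet $F_Y$. By the Riemann--Hurwitz formula,
\begin{equation}\label{eqRH}
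(K_Y+F_Y)\cdot C\le k\Big(\frac{m^2}2+26m\Big).
\end{equation}

Next, consider the forms $\eta_l=x^{3m/4+l}S(x)\,dx/y$, for $0\le l\le 11m/2-2$. Up to a constant,
\[
\|\eta_l\|^2=\int_\C\frac{f_l(x)}{|x^m-t^m|^{3/2}}\,dA(x),\qquad f_l=|x|^{3m/2+2l}\,|S|^{1/2}\,|R|^{-1/2}.
\]
We have $f_l=O(|x|^{3m/2})$ at $0$, and $f_l=O(|x|^{-4})$ at infinity. It follows that $\|\eta_l\|^2$ is locally bounded for finite $t$, apart from a logarithmic growth at the roots of $R$. It also follows that $\|\eta_l\|^2=O(|t|^{-3m/2})$ as $t\to\infty$.

By the norm estimates of \cite{schmid}, the $\eta_l$ are sections of the canonical extension $E|_C$ which vanish along $\frac{3m}4\,t^*(\infty)$. They are generically independent, and every quotient of $E|_C$ has non-negative degree. Therefore $\deg E|_C\ge k\cdot\frac{3m}4\big(\frac{11m}2-1\big)$, and
\[
\frac{p+1}2\,\gamma\,L_0\cdot C=\frac{m+2}{8m-1}\deg E|_C\ \ge\ k\Big(\frac{33}{64}\,m^2+O(m)\Big).
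\]
For large $m$, this exceeds \eqref{eqRH}. This ends the proof of Theorem \ref{thmsharp}. \qed

\section{Shimura varieties of abelian type}\label{secab}

To remove the hypothesis on $L_\alpha$, we need to bound the boundary in terms of the Hodge bundle. We do so by averaging the theta function. This idea goes back to Weissauer \cite{wei}, and the next lemma is a geometric form of the height inequalities of Autissier \cite{aut} and de Jong--Shokrieh \cite{dJS}. We include the short proof.

For a symmetric matrix $B$ of size $g$, write $B[v]={}^tvBv$. If $B$ is integral and positive semidefinite, let
\[
I(B)=\int_{[0,1]^g}\min_{v\in\Z^g}B[v+x]\,dx .
\]

\begin{lem}\label{lemtheta}
Let $F=\sum F_i$ be a simple normal crossing divisor on a projective manifold $Y$. Consider a family of principally polarized abelian varieties over $Y\setminus F$, with unipotent local monodromies $Z\mapsto Z+B_i$ in suitable symplectic bases. Let $\lambda_H$ be the determinant of the extended Hodge bundle. Then $\lambda_H-\sum_iI(B_i)F_i$ is pseudo-effective. Moreover, $I(B)\ge\frac{\rk B}{2\pi e}$ for every integral positive semidefinite $B$.
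\end{lem}

\begin{proof}
On $\mathbb H_g$, let
\[
\varphi(Z)=4\int_{[0,1]^{2g}}\log\Big|\sum_{v\in\Z^g}e^{\pi iZ[v+x]+2\pi i(v+x)\cdot y}\Big|\,dx\,dy .
\]
This function is plurisubharmonic. The sum $\varphi+\log\det\operatorname{Im}Z$ is the mean of $\log\|\vartheta\|^4$ over the abelian variety, where $\vartheta$ is Riemann's theta function. It is therefore finite everywhere and invariant under $\mathrm{Sp}_{2g}(\Z)$. So $\varphi$ is the weight of a semipositive singular metric on $\lambda_H$ over $Y\setminus F$, in the standard frame.

Near a general point of $F_i=\{w=0\}$, this frame generates $\lambda_H$. By the nilpotent orbit theorem \cite{schmid}, we have $\operatorname{Im}Z\ge\frac1{2\pi}\log(\varepsilon/|w|)\,B_i+\varepsilon\,\mathrm{Id}$ for some $\varepsilon>0$. The series is then $O\big(|w|^{\frac12\min_vB_i[v+x]}\big)$, uniformly in $x$ and $y$. Hence $\varphi\le I(B_i)\log|w|^2+O(1)$. The metric thus extends to $Y$, with Lelong number at least $I(B_i)$ along $F_i$. This proves the first claim.

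Let $\rho=\rk B>0$. The euclidean lattice $\Z^g/\ker B$ has covolume at least $1$. A uniform random point of its Voronoi cell has non-negative entropy, and its second moment is $I(B)$. For a given second moment, the Gaussian law has the largest entropy. So $0\le\frac\rho2\log\big(2\pi e\,I(B)/\rho\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmab}]
Assume first that $G$ is $\Q$-simple and that $M=G$. Write $\Omega=\Omega_1\times\dots\times\Omega_d$, and let $p=\dim V$ and $\lambda=j^*L_0/h$. Since $p\ge6r_\Omega$, Theorem \ref{thmpsef} and \eqref{eqgamma} show that
\begin{equation}\label{eqab1}
K_{\wV}+F-\frac{p+1}{d\,r_\Omega}\,\lambda\quad\text{is pseudo-effective.}
\end{equation}

Let $\widetilde G$ be the simply connected cover of $G$, and let $\widetilde\Gamma\subset\widetilde G(\Q)$ be the preimage of $\Gamma$. It preserves a lattice in the symplectic representation. By Zarhin's trick, we may replace this representation by the sum of eight copies of it, and assume that $\widetilde\Gamma$ maps to $\mathrm{Sp}_{2g}(\Z)$. By Lemma \ref{lemkilling}, the curvature form of $\lambda_H$ restricts on $\Omega$ to $\beta\,\omega_\Berg/h$, for some $\beta>0$.

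Since $\Gamma$ is neat, the monodromy around a component $F_i$ of $F$ is $\exp(\mathsf n_i)$, where $\mathsf n_i\ne0$ is a rational nilpotent element. The exponential of $\mathsf n_i$ in $\widetilde G$ belongs to $\widetilde\Gamma$, so it defines an integral matrix $B_i$. We claim that $\rk B_i\ge\beta d$.

Indeed, $\mathsf n_i$ is the image of the standard nilpotent under a homomorphism $\mathfrak{sl}_2(\mathbb R)\to\mathfrak g_{\mathbb R}$ inducing a totally geodesic holomorphic map $\mathbb H_1\to\Omega$ (see \cite{schmid} or \cite[Chapter III]{AMRT}). Let $\omega_1$ be the curvature form of the Hodge bundle on $\mathbb H_1$; as a metric, it has curvature $-2$. The symplectic representation restricts to $\rk B_i$ standard representations of $\mathfrak{sl}_2$ and some trivial ones. So the form of $\lambda_H$ pulls back to $(\rk B_i)\,\omega_1$. On the other hand, $\mathsf n_i$ is rational and $G$ is $\Q$-simple, so each projection $\mathbb H_1\to\Omega_j$ is non-constant. On $\Omega_j$, the holomorphic sectional curvature of $\omega_\Berg/h$ is at least $-2$, so this form pulls back to at least $\omega_1$. Summing over $j$ proves the claim.

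Apply Lemma \ref{lemtheta} on the cover of $\wV$ defined by a neat subgroup of finite index in $\widetilde\Gamma$. A divisor lying over $F_i$ with ramification index $m$ has matrix $mB_i$, and $I(mB_i)=mI(B_i)$. Pushing forward, we find that $\beta\lambda-\sum_iI(B_i)F_i$ is pseudo-effective. By the claim, so is $\frac{2\pi e}d\lambda-F$. Adding \eqref{eqab1}, we see that
\[
K_{\wV}-\frac{p+1-2\pi e\,r_\Omega}{d\,r_\Omega}\,\lambda
\]
is pseudo-effective. Since $\lambda$ is big, $V$ is of general type.
\medskip

In general, the monodromy group of $V$ is neat, so its Zariski closure is connected and equal to $M$. Let $X_i$ be the quotient defined by the image of $\Gamma\cap M$ in $M_i^{\mathrm{ad}}$. It is neat and of abelian type, and its irreducible factors have rank at most $r_\Omega$. Now $\wV\setminus F$ itself maps generically finitely to $\prod X_i$, and each $V_i$ is of general type by the first part.

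We conclude by induction on $s$, for any variety generically finite over a subvariety of $V_1\times\dots\times V_s$ and dominating each factor. The image $V'$ of $V$ in $V_2\times\dots\times V_s$ is of general type by induction. The components of a general fiber of $V\dashrightarrow V_1$ are generically finite over the members of a family covering $V'$, so they are of general type. The Kodaira dimension is additive over a base of general type \cite{vie}, and therefore $V$ is of general type.
\end{proof}

\end{document}
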